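\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,float,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\floatstyle{ruled}
\newfloat{algorithm}{t}{loa}
\floatname{algorithm}{Algorithm}
\renewcommand{\Pr}{\mathop{\bf Pr\/}}
\newcommand{\E}{\mathop{\bf E\/}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathcal T}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\sgn}{\mathrm{sign}}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Learning Overcomplete RIP Dictionaries with Arbitrary Supports}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{dictionary learning} we see random examples $Y=AX$, where $X$ is $k$-sparse, and must find the $n\times m$ matrix $A$. Arora, Ge and Moitra solved this problem in polynomial time for incoherent dictionaries, sparsity below $\sqrt n$, and nearly independent supports. They asked whether the \emph{restricted isometry property} (RIP) suffices. We give a polynomial time algorithm for every dictionary with RIP of order $3k(m/k)^\eta$ and isometry constant $c/\sqrt{\log m}$, for any fixed $\eta>0$. For a random dictionary and any fixed $\gamma>0$, this allows $k=n/\log^{1+\gamma}n$ when $m\le n\,\polylog\, n$, and $k=n^{1-\gamma}$ when $m$ is any polynomial in $n$.

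Our algorithm uses the randomness of the nonzero values of $X$, and lets their locations be \emph{arbitrarily correlated}. The dictionary need not be identifiable in this generality, but we always find a polynomial-size list that contains approximations to all of its columns. Under mild conditions we extract the dictionary from the list. For $\pm1$ values we recover it exactly, which answers a question of Awasthi and Vijayaraghavan for dictionaries with $n\,\polylog\, n$ columns.
\end{abstract}

\section{Introduction}

A \emph{dictionary} for a family of signals is a matrix $A\in\R^{n\times m}$ such that each signal is a combination of a few columns of $A$. Useful dictionaries are typically \emph{overcomplete}, with $m>n$. The problem of inferring one from data, called \emph{dictionary learning} or \emph{sparse coding}, goes back to Olshausen and Field \cite{OF}. A natural benchmark is the easier problem of sparse recovery, in which $A$ is known and we only have to find $X$ from $AX$. Two conditions on $A$ are standard there.

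\begin{definition}
Let $A$ have unit columns. It is \emph{$\mu$-incoherent} if $|\ip{A_i,A_j}|\le\mu/\sqrt n$ for all $i\ne j$. It is \emph{$(K,\delta)$-RIP} if $\|A_S^TA_S-I\|\le\delta$ for every set $S$ of at most $K$ columns.
\end{definition}

Incoherence permits sparse recovery up to sparsity about $\sqrt n/2\mu$ \cite{DH}. RIP permits it up to sparsity $K/2$ \cite{CT,Can}. The second bound can be far larger, because a random dictionary is $(K,\delta)$-RIP once $n$ exceeds a constant times $\delta^{-2}K\log(em/K)$ \cite{BDDW}.

Arora, Ge and Moitra \cite{AGM} learn a $\mu$-incoherent dictionary in polynomial time when $k\le c\min(\sqrt n/(\mu\log n),m^{1/2-\eta})$. They assume that any constant number of columns occur together at most a constant factor more often than they would under independence. They left RIP dictionaries as an open problem. The main result of this paper is an algorithm for RIP dictionaries of any polynomial overcompleteness, which also needs almost nothing about which columns occur together.

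\subsection{Related Works}

\paragraph{Nearly independent supports}
Square dictionaries were treated in \cite{SWW}, and at linear sparsity in \cite{SQW}. For incoherent overcomplete dictionaries, \cite{AGM,AAN,AGMM} work below sparsity $\sqrt n$. The algorithm of \cite{ABGM} goes beyond $\sqrt n$ in quasi-polynomial time, for a special class of dictionaries. Novikov and White \cite{NW} reach sparsity $n/\log^{6+\gamma}n$ in polynomial time. They assume uniformly random supports, and in addition to RIP they require a nearly tight frame with $\mu=O(\log n)$ and $m\le n^2$. The recent analysis of iterative thresholding from a random start in \cite{CMNPT} is for orthogonal dictionaries. When all the coordinates of $X$ are independent, overcomplete independent component analysis also applies \cite{GVX}.

\paragraph{Sum-of-squares algorithms}
Barak, Kelner and Steurer \cite{BKS} and Ma, Shi and Steurer \cite{MSS} reduce the problem to noisy tensor decomposition; see also \cite{SS}. The algorithm of \cite{MSS} handles linear sparsity, and runs in polynomial time when both $\|A\|$ and the target accuracy are constants. Constant $\|A\|$ forces $m=O(n)$. These works need neither RIP nor values bounded away from zero, and in these respects they are more general than ours. They do need any two coordinates to be rarely active together, so that a moment tensor of $Y$ is close to $\sum_iA_i^{\otimes d}$. This fails for arbitrary supports.

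\paragraph{Arbitrary supports}
The closest work is that of Awasthi and Vijayaraghavan \cite{AV}. In their \emph{semirandom} model an inverse-polynomial fraction of the supports are random and the rest are adversarial. They learn incoherent dictionaries in this model for
\[
k\le \sqrt n\big/\big((\mu\|A\|m/n)^{O(1)}\polylog\, m\big),
\]
and can replace $\sqrt n$ by $n^{2/3}$ if all the supports are random. For $\pm1$ values they also show, by an exponential time search, that an RIP dictionary is identifiable at nearly linear sparsity if every triple of columns sometimes occurs together. They ask for a polynomial time algorithm at nearly linear sparsity, either under this triples condition or in the semirandom model.

\subsection{Our Results}

Throughout, $n\le m$ and $m$ is sufficiently large. The numbers $C\ge1$, $\eta>0$ and $b\ge10$ are arbitrary constants, and $q=m^{-b}$. The small constant $c>0$ and the exponents of our polynomials may depend on these and on the constants hidden in the hypotheses. We keep the assumptions of \cite{AGM} on the nonzero values.

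\begin{definition}[Distribution class $\Gamma$]
A random vector $X\in\R^m$ with support $\Omega$ is in class $\Gamma$ if $|\Omega|\le k$ and, conditioned on $\Omega$, the values $X_i$ for $i\in\Omega$ are independent, have mean zero and satisfy $1\le|X_i|\le C$. The distribution of $\Omega$ is arbitrary, and the distributions of the values may depend on $\Omega$. The \emph{frequency} of column $i$ is $q_i=\Pr[i\in\Omega]$.
\end{definition}

Two dictionaries are \emph{$\epsilon$-close} if their columns are within distance $\epsilon$ of each other after a permutation and sign changes. We consider two conditions on the dictionary:
\begin{description}\itemsep0pt
\item[(RIP)] $A$ is $(K,c/\sqrt{\log m})$-RIP for some $K\ge3k(m/k)^\eta$.
\item[(INC)] $A$ is $\mu$-incoherent, with $\mu/\sqrt n\le m^{-\eta}$ and $k\le\sqrt n/(30\mu)$.
\end{description}

\begin{theorem}\label{thm:main}
Let $A$ satisfy {\rm(RIP)} or {\rm(INC)}. Let $X$ be in class $\Gamma$, with $q_i=\Theta(k/m)$ and $\Pr[j\in\Omega\mid i\in\Omega]\le1/(100C^2)$ for all $i\ne j$.
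\begin{itemize}\itemsep0pt
\item Given samples $Y=AX$ and any $\epsilon>0$, we can find with high probability a dictionary that is $\epsilon$-close to $A$. The running time and the number of samples are $\poly(m,\log1/\epsilon)$.
\item If each coordinate of each sample has independent Gaussian noise of known standard deviation $\sigma\le c/\sqrt{\log m}$, we can achieve accuracy $m^{-b}$ in time $\poly(m)$.
\end{itemize}
\end{theorem}

\paragraph{Remark:}
(i) For any fixed $\gamma>0$ and a suitable $\eta$, a random dictionary satisfies (RIP) with
\[
k=n/\log^{1+\gamma}n\quad\text{if }m\le n\,\polylog\, n,\qquad\qquad k=n^{1-\gamma}\quad\text{if }m\le\poly(n).
\]
(ii) Condition (INC) removes both the logarithm and the term $m^{1/2-\eta}$ from the sparsity bound of \cite{AGM}. Its bound on $\mu$ holds for the dictionaries called incoherent there, those with $\mu=O(\log n)$, whenever $m\le\poly(n)$. (iii) The moment assumptions of \cite{AGM} make $\Pr[j\in\Omega\mid i\in\Omega]=O(k/m)$, whereas we allow a constant.

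\medskip
Some condition on the supports is needed to identify $A$, as observed in \cite{AV}. For example, the uniform distribution on the $24$ vectors $\pm e_i\pm e_j$ in $\R^4$ does not change if we replace the standard basis by a normalized Hadamard basis. Any one of the following conditions is enough for us.

\begin{definition}\label{def:sep}
A distribution in $\Gamma$ is \emph{separating} if at least one of the following holds.
\begin{enumerate}\itemsep0pt
\item[(a)] $\Pr[j\in\Omega\mid i\in\Omega]\le1/(100C^2)$ for all $i\ne j$.
\item[(b)] For every $i$ and every set $T$ of at most $17C^2$ other indices, $\Pr[1\le|X_i|\le1.1,\ \Omega\cap T=\emptyset]\ge q$.
\item[(c)] $C=1$, and $\Pr\big[|\Omega\cap S|\notin\{0,2\}\big]\ge q$ for every set $S$ of four indices.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:arb}
Let $X$ be in class $\Gamma$ with all $q_i\ge q$. Suppose that {\rm(RIP)} holds and $\max_iq_i=O(\min_iq_i)$, or that {\rm(INC)} holds, or that $A$ is $(k+1,m^{-\eta})$-RIP. In time $\poly(m)$ we can find a list that, with high probability, contains a vector within distance $m^{-b}$ of each column of $A$. If $X$ is separating, we can also find a dictionary that is $m^{-b}$-close to $A$. Both statements tolerate the noise in Theorem~\ref{thm:main}.
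\end{theorem}

For $\pm1$ values, (RIP) suffices even when the frequencies are very unequal.

\begin{theorem}\label{thm:sign}
Let $A$ satisfy {\rm(RIP)}. Let $X$ be in class $\Gamma$ with all $q_i\ge q$, and suppose that condition {\rm(c)} holds. Given noiseless samples, we can recover $A$ exactly, up to a permutation and signs, in time $\poly(m)$ and with high probability.
\end{theorem}

\paragraph{Remark:}
The triples condition of \cite{AV} implies (c). The isometry constant of order $K$ is at most $O(K/k)$ times that of order $k$ \cite{NT}, so when $m/k\le\polylog\, m$ every $(k,1/\log m)$-RIP matrix satisfies (RIP). Thus Theorem~\ref{thm:sign} answers the question of \cite{AV} for $m\le n\,\polylog\, n$. Condition (b) holds if an inverse-polynomial fraction of the supports are uniformly random, $k\le m/2$, and each value has magnitude at most $1.1$ with inverse-polynomial probability. So for random dictionaries Theorem~\ref{thm:arb} reaches $k=n^{1-\gamma}$ in this semirandom setting, for any polynomial $m$. In \cite{AV} the adversary fixes a list of $N$ supports, rather than a distribution. This makes no difference, since a random subsample of size $p$ is within total variation distance $p^2/N$ of $p$ independent draws from the list.

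\subsection{Proof Outline}

If $v$ is a column of $A$, then $\ip{v,Y}$ is close to $0$ or has magnitude at least about $1$. If instead $v$ has small inner products with all the columns, then $\ip{v,Y}$ is roughly a mixture of Gaussians, which cannot have such a gap. This observation is used in \cite{AV} to \emph{test} a given vector. We use it to \emph{search}, in three steps.

\medskip\noindent{\bf The Certificate:}
Let $f$ be a polynomial that is flat near $0$ and on $\pm[1,C]$, and rises in between. For a column $v$, the vector $\E[f(\ip{v,Y})Y]$ is long although $\E f'(\ip{v,Y})$ is small. Stein's identity rules this out for Gaussian values. Section~\ref{sec:cert} bounds the error in Stein's identity by a matrix $L(v)$ that depends polynomially on $v$ and has bounded Frobenius norm. The bound is proved for one support at a time, so the distribution of the supports plays no role. It has a sum-of-squares proof, so one semidefinite program finds a valid $L$. The principle is akin to Friedgut's junta theorem \cite{Fri}. A related dichotomy between Gaussian behavior and large coefficients appears in the anti-concentration certificates of \cite{BKRTV}.

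\medskip\noindent{\bf Rounding:}
Every valid $L$ must have $A_i$ close to the top eigenspace of $L(A_i)$, which has constant dimension. We do not know $A_i$, but Section~\ref{sec:round} shows how to list approximations to the values of $L$. We adapt the rounding by Gaussian contractions under spectral norm constraints of \cite{MSS}, which builds on \cite{BKS}.

\medskip\noindent{\bf From a List to the Dictionary:}
Section~\ref{sec:recover} improves the candidates by thresholded averaging, as in \cite{AGM,AV}, and discards the spurious ones by a variant of the test in \cite{AV}. Section~\ref{sec:refine} obtains the dependence on $\log1/\epsilon$, and Section~\ref{sec:peel} proves Theorem~\ref{thm:sign}.

\medskip\noindent{\bf NOTATION:}
We write $A_i$ for a column of $A$, $A_S$ for a submatrix of columns, $\|\cdot\|$ for the Euclidean or spectral norm, and $\|\cdot\|_F$ for the Frobenius norm. We set $\sgn(0)=0$. A \emph{support} is a value that $\Omega$ takes with positive probability. ``With high probability'' means with probability $1-m^{-\Delta}$, for any desired constant $\Delta$. Running times count arithmetic operations on real numbers. Every estimation step uses fresh samples.

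\section{Regular Instances}

We first isolate the properties that the algorithm uses. The \emph{interference} at column $i$ is
\[
\lambda_i=\lambda_i(\Omega)=\|A_{\Omega\setminus\{i\}}^TA_i\|.
\]

\begin{definition}
Let $s$ be a power of two and let $\delta\le1$. The instance $(A,X)$ is \emph{$(s,\delta)$-regular} if
\begin{enumerate}\itemsep0pt
\item[(R1)] $\|A_\Omega\|\le2$ for every support $\Omega$;
\item[(R2)] $\lambda_i(\Omega)\le\delta$ for every $i\in[m]$ and every support $\Omega$;
\item[(R3)] $\sum_{j\ne i}\ip{A_i,A_j}^{2s}\le1$ for every $i$.
\end{enumerate}
Column $i$ is \emph{visible} if $q_i\ge q$ and $\E\lambda_i^{2s}\le q_i$.
\end{definition}

\begin{lemma}\label{lem:regular}
Let $X$ be in class $\Gamma$.
\begin{enumerate}\itemsep0pt
\item Suppose $A$ is $(K,\delta)$-RIP with $K\ge3k(m/k)^\eta$ and $\delta\le1/2$. Then the instance is $(s,\delta)$-regular for $s\ge1/\eta$, and $\E\lambda_i^{2s}\le(2\delta^2)^s\max_jq_j$ for every $i$.
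\item Suppose that all $q_i\ge q$, and that $A$ satisfies {\rm(INC)} or is $(k+1,m^{-\eta})$-RIP. Then the instance is $(s,m^{-\eta/2})$-regular for $s\ge b/\eta$, and every column is visible.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case (R1) is immediate, and (R2) holds because $\lambda_i$ is the norm of a column of $A_S^TA_S-I$ for $S=\Omega\cup\{i\}$. Fix $i$ and put $K'=K-1$, so that $(K'/k)^s\ge m/k$. Let $T$ consist of the $K'$ indices $j\ne i$ with the largest $|\ip{A_i,A_j}|$, or of all of them if there are fewer. Then $\sum_{j\in T}\ip{A_i,A_j}^2\le\delta^2$, and every other $j\ne i$ has $\ip{A_i,A_j}^2\le\delta^2/K'$. So the sum in (R3) is at most $\delta^{2s}(1+m/K'^s)\le1$.

Write $\lambda_i^2=x+y$, where $x$ is the contribution of $T$, and let $q_*=\max_jq_j$. We have $x\le\delta^2$ and $\E x\le\delta^2q_*$. We also have $y\le\delta^2k/K'$ and $\E y\le\delta^2q_*m/K'$. Hence $\E x^s$ and $\E y^s$ are both at most $\delta^{2s}q_*$. The claimed bound follows from $(x+y)^s\le2^{s-1}(x^s+y^s)$.

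In the second case, (R1) and (R2) follow from RIP as before. Under (INC) they follow from Gershgorin's theorem and from $\lambda_i^2\le k\mu^2/n\le\mu/\sqrt n$. Thus $\lambda_i^{2s}\le m^{-\eta s}\le q$. Every $j$ lies in some support, so $\ip{A_i,A_j}^{2s}\le q$ for $j\ne i$, and (R3) follows.
\end{proof}

In particular, under the hypotheses of Theorem~\ref{thm:arb} the instance is $(s,c/\sqrt{\log m})$-regular for a constant $s$, and all columns are visible. From now on $s$ is a constant and the instance is $(s,\delta)$-regular.

We will often condition on $\Omega$ and consider a linear form $N=\sum_{j\in\Omega}y_jX_j$. By independence and Hoeffding's inequality, for every constant $p$,
\begin{equation}\label{eq:subg}
\|y\|^2\le\E N^2\le C^2\|y\|^2,\qquad\Pr[|N|>t]\le2e^{-t^2/(2C^2\|y\|^2)},\qquad\E|N|^p=O(\|y\|^p).
\end{equation}
For example, $\E[\ip{r,Y}^2\mid\Omega]\le4C^2$ for a unit vector $r$. Also, $\ip{A_i,Y}-X_i$ is such a form with $\|y\|=\lambda_i$. So there is a constant $\kappa_1\ge1$, depending only on $s$ and $C$, such that
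\begin{equation}\label{eq:moment}
\E\ip{A_i,Y}^{2s}\le\kappa_1q_i\qquad\text{for every visible }i.
\end{equation}

\section{The Certificate}\label{sec:cert}

In this section $\theta\in(0,1)$ is a constant, to be fixed in Section~\ref{sec:round}. Hidden constants depend only on $s$, $C$ and $\theta$. Define
\[
h(z)=z^{s+1}(1-z^2/C^2)^{\ell},\qquad f(z)=\int_0^zh(t)^2\,dt\Big/\int_0^1h(t)^2\,dt.
\]
The polynomial $f$ is odd, nondecreasing and divisible by $z^{2s+3}$. Moreover $f(1)=1$, and $f'$ is a square. On $[1,C]$ we have $h^2\le C^{2s+2}(1-1/C^2)^{2\ell}$, while the interval $[1/4,1/2]$ contributes at least $4^{-2s-3}(1-1/(4C^2))^{2\ell}$ to the denominator. We can therefore fix a constant $\ell$ for which $f'(z)\le\theta$ whenever $1\le|z|\le C$.

\begin{lemma}\label{lem:column}
Suppose $\delta$ is at most a small enough constant. For every visible $i$ and every unit vector $r$ with $\ip{r,A_i}\ge0$,
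\[
\E f'(\ip{A_i,Y})\le2\theta q_i\qquad\text{and}\qquad\E[f(\ip{A_i,Y})\ip{r,Y}]\ge q_i(\ip{r,A_i}-\theta).
\]
\end{lemma}

\begin{proof}
Write $\ip{A_i,Y}=X_i+N$, and let $g$ be $f$ or $f'$. Condition on $\Omega$. By \eqref{eq:subg}, the $L^2$ norm of $g(X_i+N)-g(X_i)$ is $O(\lambda_i)=O(\delta)$ if $i\in\Omega$. If $i\notin\Omega$ it is $O(\lambda_i^{2s+2})=O(\delta\lambda_i^{2s})$, because $z^{2s+2}$ divides $g$. Since $i$ is visible, the average of this norm over $\Omega$ is $O(\delta q_i)$. By Cauchy--Schwarz, applied for each $\Omega$, replacing $\ip{A_i,Y}$ with $X_i$ changes the two expectations in the lemma by $O(\delta q_i)\le\theta q_i$. Finally, $\E f'(X_i)\le\theta q_i$ and $\E[f(X_i)Y]=\E[f(X_i)X_i]A_i$, where $\E[f(X_i)X_i]\ge q_i$.
\end{proof}

Let $\mathbb S$ be the set of pairs $(v,r)$ of unit vectors in $\R^n$. For polynomials $P,Q$ in $(v,r)$, write $P\preceq Q$ if $Q-P$ agrees on $\mathbb S$ with a sum of squares of polynomials of degree $O(1)$. Such inequalities can be added, averaged, and multiplied by sums of squares. Recall that nonnegative quadratic forms, nonnegative univariate polynomials and nonnegative forms in two variables are all sums of squares. The next lemma is the key to the paper.

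\begin{lemma}\label{lem:stein}
There is a constant $\kappa_2$ such that
\[
\E[f(\ip{v,Y})\ip{r,Y}]\ \preceq\ 4C^2\E f'(\ip{v,Y})+\E[\ip{v,Y}^{2s}]\Big(\theta+\kappa_2\sum_{j=1}^m\ip{A_j,v}^{6s}\ip{A_j,r}^2\Big).
\]
\end{lemma}

Both sides are linear in the distribution of $Y$, so it suffices to prove this conditioned on $\Omega$. Until the end of the proof we fix $\Omega$ and write
\[
\alpha_j=\ip{A_j,v},\qquad\beta_j=\ip{A_j,r},\qquad V=\sum_{j\in\Omega}\alpha_j^2,\qquad Z=\ip{v,Y},\qquad Z_j=Z-\alpha_jX_j.
\]
By (R1), $V\preceq4$ and $\sum_{j\in\Omega}\beta_j^2\preceq4$. We need two moment bounds. The second is a form of certifiable hypercontractivity \cite{BBHKSZ}.

\begin{claim}\label{claim:mom}
{\rm(1)} $V^s\preceq\E Z^{2s}$. {\rm(2)} If $j\in\Omega$ and $2s\le a+a'=O(1)$, then $\pm\alpha_j^a\E Z_j^{a'}\preceq O(1)V^s$.
\end{claim}

\begin{proof}
We have $V\preceq\E Z^2$, and $\E Z^{2p}-(\E Z^p)^2=\E(Z^p-\E Z^p)^2\succeq0$. Also $0\preceq P\preceq Q$ implies $P^2\preceq Q^2$. Since $s$ is a power of two, repeated squaring gives (1).

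For (2), let $Z_j'$ be an independent copy of $Z_j$ and let $p\ge1$. The form $(z-z')^{2p}-z^{2p}+2pz^{2p-1}z'$ is nonnegative by convexity, so $\E Z_j^{2p}\preceq\E(Z_j-Z_j')^{2p}$. By symmetry, the right side is a combination of squares of monomials in the $\alpha$'s, with coefficients at most $(2p)!(2C)^{2p}$. Each of these squares has coefficient at least one in $V^p$. Thus $\E Z_j^{2p}\preceq O(1)V^p$. It follows that a monomial $P$ in $(\alpha_j,Z_j)$ of constant degree $d\ge s$ satisfies $\E P^2\preceq O(1)V^d\preceq O(1)V^s$. Now write $\alpha_j^aZ_j^{a'}=PQ$ for two such monomials, and use $\pm2PQ\preceq P^2+Q^2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:stein}]
Let $j\in\Omega$. Expand $\E[X_jZ^p]-\E[X_j^2]\,\alpha_j\E[pZ^{p-1}]$ using $Z=Z_j+\alpha_jX_j$ and the independence of $X_j$ and $Z_j$. The term without $\alpha_j$ vanishes because $\E X_j=0$. The two terms linear in $\alpha_j$ cancel. What remains is $\alpha_j^2$ times a combination of the polynomials $\alpha_j^a\E Z_j^{p-2-a}$, with bounded coefficients. Every monomial $z^p$ of $f$ has $p\ge2s+3$. So by Claim~\ref{claim:mom} there are polynomials $R_j$ and a constant $\kappa$ with
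\[
\E[X_jf(Z)]=\E[X_j^2]\,\alpha_j\E f'(Z)+\alpha_j^2R_j,\qquad\pm R_j\preceq W:=\kappa V^s.
\]
Multiplying by $\beta_j$ and summing over $j\in\Omega$ gives
\[
\E[f(Z)\ip{r,Y}]=\E f'(Z)\sum_{j\in\Omega}\E[X_j^2]\alpha_j\beta_j+\sum_{j\in\Omega}\alpha_j^2\beta_jR_j.
\]
Since $\E f'(Z)\succeq0$ and $2\alpha_j\beta_j\preceq\alpha_j^2+\beta_j^2$, the first term is $\preceq4C^2\E f'(Z)$.

For the second term, put $\gamma=\theta/(4\kappa)$. The identity
\[
(\gamma+\beta_j)^2(W-R_j)+(\gamma-\beta_j)^2(W+R_j)=2W(\gamma^2+\beta_j^2)-4\gamma\beta_jR_j
\]
shows that $\beta_jR_j\preceq\frac W2(\gamma+\beta_j^2/\gamma)$. We also have the univariate inequality $\alpha_j^2\preceq\gamma^2+\gamma^{2-6s}\alpha_j^{6s}$. Therefore
\[
\sum_{j\in\Omega}\alpha_j^2\beta_jR_j\preceq\frac W2\sum_{j\in\Omega}\big(\gamma\alpha_j^2+\gamma\beta_j^2+\gamma^{1-6s}\alpha_j^{6s}\beta_j^2\big)\preceq V^s\Big(\theta+\kappa_2\sum_{j=1}^m\alpha_j^{6s}\beta_j^2\Big),
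\]
where $\kappa_2=\kappa\gamma^{1-6s}/2$. Part (1) of Claim~\ref{claim:mom} completes the proof.
\end{proof}

Everything in Lemma~\ref{lem:stein} can be estimated from samples, except for the sum over $j$. We make that sum the unknown of a convex program.

\begin{definition}
Let $\mathcal H=(\R^n)^{\otimes2s}$, and let $\mathcal F$ be the space of $n\times n$ matrices with the Frobenius norm. A tensor $\T\in\mathcal H\otimes\mathcal H\otimes\mathcal H\otimes\mathcal F$ is \emph{$\kappa$-bounded} if its three flattenings with row modes $\{1\}$, $\{2\}$ and $\{1,2\}$ have spectral norm at most $\kappa$. We write $L_\T(v)=\T(v^{\otimes2s},v^{\otimes2s},v^{\otimes2s},\cdot)\in\mathcal F$ and
\[
\Phi_\T(v,r)=4C^2\E f'(\ip{v,Y})+\E[\ip{v,Y}^{2s}]\big(\theta+r^TL_\T(v)r\big)-\E[f(\ip{v,Y})\ip{r,Y}].
\]
\end{definition}

\begin{lemma}\label{lem:sdp}
In time $\poly(m)$ we can find, with high probability, a $2\kappa_2$-bounded tensor $\T$ such that $\Phi_\T\ge-\theta q$ everywhere on $\mathbb S$.
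\end{lemma}

\begin{proof}
Let $\psi_j=A_j^{\otimes2s}$ and $\T^*=\kappa_2\sum_j\psi_j\otimes\psi_j\otimes\psi_j\otimes A_jA_j^T$. Lemma~\ref{lem:stein} says that $\Phi_{\T^*}\succeq0$. Each of the three flattenings of $\T^*$ has the form $\kappa_2U_1U_2^T$, where each Gram matrix $U_a^TU_a$ has entries $\ip{A_i,A_j}^p$ for some $p\ge2s$. By (R3) and Gershgorin's theorem these Gram matrices have norm at most $2$. So $\T^*$ is $2\kappa_2$-bounded.

Define $\hat\Phi_\T$ using estimated moments of $Y$. With $\poly(m)$ samples, the absolute values of the coefficients of $\hat\Phi_\T-\Phi_\T$ sum to at most $\theta q/3$, simultaneously for all $2\kappa_2$-bounded $\T$. Every monomial $P$ in $(v,r)$ of bounded degree satisfies $\pm P\preceq(1+P^2)/2\preceq1$. Hence the semidefinite program
\[
\text{find a $2\kappa_2$-bounded $\T$ with }\ \hat\Phi_\T+\theta q/3\succeq0
\]
is feasible, with solution $\T^*$.

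An approximate solution is enough, and can be found as follows. Let $\chi$ be the vector of elements of an $L^2(\mathbb S)$-orthonormal basis for the polynomials of the relevant bounded degree. A sum of squares has the form $\chi^TQ\chi$ with $Q$ positive semidefinite, and the trace of $Q$ is its mean on $\mathbb S$. For $\T^*$ this mean is at most $\poly(m)$. We minimize the $L^2$ distance between $\hat\Phi_\T+\theta q/3$ and $\chi^TQ\chi$ over the resulting polynomially bounded convex set of pairs $(\T,Q)$. The minimum is zero, and we can reach any inverse-polynomial value in polynomial time. By rotation invariance, the supremum on $\mathbb S$ of a polynomial of bounded degree is at most $\poly(n)$ times its $L^2$ norm. So we can ensure that $\hat\Phi_\T+\theta q/3\ge-\theta q/3$ on $\mathbb S$, which implies the lemma.
\end{proof}

\section{Rounding the Certificate}\label{sec:round}

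The tensor that we find need not be close to $\T^*$. We will only use that it is bounded and that it satisfies the inequality in Lemma~\ref{lem:sdp}. Boundedness lets us guess $L_\T(A_i)$ without knowing $A_i$.

\begin{claim}\label{claim:net}
Let $\kappa,\rho>0$ be constants. From a matrix $\hat M$ we can compute a set of $O(1)$ vectors, each of norm at most $\kappa$, with the following property. If $\|M-\hat M\|\le\rho$, $\|M\|_F\le\kappa$ and $\|\psi\|=1$, then one of the vectors is within $4\rho$ of $M\psi$.
\end{claim}

\begin{proof}
Let $U$ be the span of the top $d=\lceil\kappa^2/\rho^2\rceil$ left singular vectors of $\hat M$. Output a $\rho$-net of the ball of radius $\kappa$ in $U$. We have $\sigma_{d+1}(M)\le\rho$, so $\sigma_{d+1}(\hat M)\le2\rho$ by Weyl's inequality. Hence $M\psi$ is within $3\rho$ of $U$.
\end{proof}

\begin{lemma}\label{lem:range}
Let $\kappa$ and $\theta$ be constants. Given a $\kappa$-bounded $\T$, we can compute in time $\poly(m)$ a random list of matrices of Frobenius norm at most $\kappa$ such that, for each fixed unit vector $v$, with high probability one of them is within $\theta$ of $L_\T(v)$ in Frobenius norm.
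\end{lemma}

\begin{proof}
Put $\psi=v^{\otimes2s}$ and $\rho=\theta/16$. For $x\in\mathcal H$, view $M(x)=\T(x,\cdot,\cdot,\cdot)$ as a linear map from the second factor to $\mathcal H\otimes\mathcal F$. Let $D=\poly(n)$ be the sum of its two dimensions. The flattening $\{1\}$ gives $\|M(\psi)\|_F\le\kappa$.

We use the bound on matrix Gaussian series \cite[Theorem 4.1.1]{Tro}: if the $g_l$ are independent standard Gaussians, and both $\sum_lM_l^TM_l$ and $\sum_lM_lM_l^T$ have norm at most $\kappa^2$, then $\E\|\sum_lg_lM_l\|\le\kappa\sqrt{2\log D}$. For the slices $M_l=M(e_l)$, the two hypotheses are the bounds on the flattenings $\{2\}$ and $\{1,2\}$.

Let $g$ be a standard Gaussian vector in $\mathcal H$, and write $g=\ip{g,\psi}\psi+g'$. The two parts are independent, and $\E\|M(g')\|\le\E\|M(g)\|$ by Jensen's inequality. So $\|M(g')\|\le2\kappa\sqrt{2\log D}$ with probability at least $1/2$. Let $t=\kappa(1+2\sqrt{2\log D})/\rho$. Independently, $\ip{g,\psi}\in[t,t+1]$ with probability $D^{-O(1)}$. If both events occur, then
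\[
\|M(g)/t-M(\psi)\|\le\big(\|M(\psi)\|+\|M(g')\|\big)/t\le\rho.
\]
In that case, applying Claim~\ref{claim:net} to $M(g)/t$ produces a vector within $4\rho$ of $\T(\psi,\psi,\cdot,\cdot)$. View both as linear maps from $\mathcal H$ to $\mathcal F$. The latter has Frobenius norm at most $\kappa$. So applying the claim to every vector just produced, now with $4\rho$ in place of $\rho$, gives a matrix within $16\rho=\theta$ of $L_\T(v)$. We repeat this for $D^{O(1)}\log m$ independent choices of $g$.
\end{proof}

\begin{algorithm}
\caption{{\sc RoughColumns}, \textbf{Input:} samples and a constant $\epsilon_0\in(0,1)$}
\begin{enumerate}\itemsep0pt\small
\item Set $\theta=\epsilon_0/(16C^2+6\kappa_1+4)$, and compute $\T$ by Lemma~\ref{lem:sdp}.
\item Compute a list of matrices $\hat L$ by Lemma~\ref{lem:range}.
\item For each $\hat L$, let $U$ be the span of the eigenvectors of $(\hat L+\hat L^T)/2$ with eigenvalue above $\theta$. Output an $(\epsilon_0/2)$-net of the unit ball of $U$.
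\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:rough}
Suppose $\delta$ is at most a small enough constant, depending on $s$, $C$ and $\epsilon_0$. Then {\sc RoughColumns} runs in time $\poly(m)$, and with high probability it outputs a vector within $\epsilon_0$ of each visible column. It uses the samples only to estimate moments of bounded order to inverse-polynomial accuracy.
\end{theorem}

\begin{proof}
Each $U$ has dimension at most $(2\kappa_2/\theta)^2$, so each net has constant size. Let $i$ be visible, and take $\hat L$ within $\theta$ of $L_\T(A_i)$. If $A_i\notin U$, let $r$ be the unit vector orthogonal to $U$ for which $\ip{r,A_i}$ is the distance from $A_i$ to $U$. Then $r^TL_\T(A_i)r\le2\theta$. Substituting Lemma~\ref{lem:column} and \eqref{eq:moment} into $\Phi_\T(A_i,r)\ge-\theta q_i$ gives
\[
q_i(\ip{r,A_i}-\theta)\le8C^2\theta q_i+3\kappa_1\theta q_i+\theta q_i.
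\]
So $A_i$ is within $\epsilon_0/2$ of $U$, and within $\epsilon_0$ of the net.
\end{proof}

\section{Recovering the Dictionary}\label{sec:recover}

\subsection{Improving the Accuracy}

Let $\phi(z)=\sgn(z)$ if $|z|>1/2$, and $\phi(z)=0$ otherwise. Define the thresholded average
\[
w(u)=\E[\phi(\ip{u,Y})Y].
\]

\begin{lemma}\label{lem:avg}
For any $u$ and $i$, let $\nu=\lambda_i+\|A_\Omega^T(u-A_i)\|$. Then $\nu\le\delta+2\|u-A_i\|$, and
\[
\big\|w(u)-\E|X_i|\cdot A_i\big\|\le6C\,\E e^{-1/(64C^2\nu^2)}.
\]
\end{lemma}

\begin{proof}
The first bound follows from (R1) and (R2). For the second, note that $\E[\sgn(X_i)Y]=\E|X_i|\cdot A_i$. Conditioned on $\Omega$, the difference $N=\ip{u,Y}-X_i$ is a linear form whose coefficient vector has norm at most $\nu$. We have $\phi(\ip{u,Y})=\sgn(X_i)$ unless $|N|>1/4$, which has probability at most $2e^{-1/(32C^2\nu^2)}$. By Cauchy--Schwarz, the conditional error in any unit direction is at most $2\cdot\sqrt2e^{-1/(64C^2\nu^2)}\cdot2C$.
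\end{proof}

Column $i$ may be rare, so we need this error to be small compared with $q_i$. We arrange this by a projection. Estimate the form $\E\ip{u,Y}^{2s}$ so accurately that on the unit ball both the error and the norm of its Hessian are at most $q$. Let $p(u)$ be the estimate plus $q\|u\|^2$. Then $p$ is convex on the unit ball.

\begin{algorithm}
\caption{{\sc ProjectedAverage}, \textbf{Input:} samples, a vector $u$, a guess $\hat q$ and an accuracy $\epsilon$}
\begin{enumerate}\itemsep0pt\small
\item Repeat $\lceil\log_2(2/\epsilon)\rceil$ times:
\item \qquad Replace $u$ by a point of $\mathcal K=\{y:\|y\|\le1,\ p(y)\le3\kappa_1\hat q\}$ within $\epsilon$ of its projection onto $\mathcal K$.
\item \qquad Compute an estimate $\hat w$ of $w(u)$ with error at most $\epsilon q/8$, and set $u=\hat w/\|\hat w\|$.
\item Output $u$.
\end{enumerate}
\end{algorithm}

\begin{theorem}\label{thm:list}
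There are constants $c_0,b'>0$, depending only on $s$, $C$ and $b$, such that the following holds whenever $0<\epsilon\le1$ and $\delta\le c_0/\sqrt{\log(2/\epsilon)}$. In time $\poly(m,1/\epsilon)$ we can find a list of unit vectors that, with high probability, contains a vector within $\epsilon$ of each visible column. This remains true if every sample is perturbed by a fixed function of $X$ of norm at most $(\epsilon/m)^{b'}$.
\end{theorem}

\begin{proof}
We choose a constant $\epsilon_0$ below, and may assume that $\epsilon\le\epsilon_0$. Run {\sc ProjectedAverage} on every output of {\sc RoughColumns} and every $\hat q\in\{q,2q,4q,\dots\}\cap[0,2]$. Fix a visible $i$. Consider a run that starts within $\epsilon_0$ of $A_i$ and has $q_i\le\hat q\le2q_i$. By \eqref{eq:moment} we have $A_i\in\mathcal K$, and every $y\in\mathcal K$ satisfies $\E\ip{y,Y}^{2s}\le7\kappa_1q_i$.

Suppose a round starts with $\|u-A_i\|\le x$, where $\epsilon\le x\le\epsilon_0$. After the projection, $\|u-A_i\|\le2x$ and so $\nu\le\delta+4x$. By \eqref{eq:subg} and Jensen's inequality,
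\[
\E\|A_\Omega^T(u-A_i)\|^{2s}\le\E\ip{u-A_i,Y}^{2s}=O(q_i).
\]
Since $i$ is visible, $\E\nu^{2s}=O(q_i)$. Split the exponential in Lemma~\ref{lem:avg} into two equal factors. Bound one using $\nu\le\delta+4x$, and bound the other by $O(\nu^{2s})$. We also have $\|\hat w/\|\hat w\|-A_i\|\le2\|\hat w-tA_i\|/t$ for $t=\E|X_i|\ge q_i$. So the error at the end of the round is at most
\[
F(\delta+4x)+\epsilon/4,\qquad\text{where }F(y)=\kappa_3e^{-1/(128C^2y^2)}
\]
and $\kappa_3$ depends only on $s$ and $C$. Choose $\epsilon_0$ so that $F(5x)\le x/4$ for all $x\le\epsilon_0$. Then choose $c_0$ so that Theorem~\ref{thm:rough} applies and $F(5\delta)\le\epsilon/4$. The new error is at most $x/2$, so the run ends within $\epsilon$ of $A_i$.

If $b'$ is large, a perturbation of the stated size changes the moments by less than the accuracy we need. It does not change the value of $\phi$ when $|N|\le1/4$, so it adds only its own norm to the bound in Lemma~\ref{lem:avg}. This can be absorbed in the error of $\hat w$.
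\end{proof}

\subsection{Discarding Spurious Vectors}

For the rest of this section, assume that $\delta\le c/\sqrt{\log m}$ and that all $q_i\ge q$. Then (R2) gives $|\ip{A_i,A_j}|\le\delta$ for $i\ne j$. Set
\[
\omega=1/(100C),\qquad\zeta=q^2/m^2,\qquad G=\{z:\ \omega<|z|<1-\omega\ \text{ or }\ |z|>C+\omega\}.
\]
For a unit vector $u$ let $\pi(u)=\Pr[|\ip{u,Y}|>1/2]$. For each $u$ in our list we estimate $\pi(u)$, $w(u)$ and $\Pr[\ip{u,Y}\in G]$. With high probability all these estimates have error at most $\zeta$, and we assume that they do.

\begin{definition}
A unit vector $u$ \emph{passes} if the estimate of $\Pr[\ip{u,Y}\in G]$ is at most $2\zeta$, and the estimate of $w(u)$ is within $2\zeta$ of $tu$ for some $t\ge q$.
\end{definition}

\begin{claim}\label{claim:pass}
Every unit vector $u$ with $\|u-A_i\|\le\zeta/(2C)$ passes.
\end{claim}

\begin{proof}
Here $\nu\le\delta+\zeta$, and $\ip{u,Y}\in G$ implies $|\ip{u,Y}-X_i|>\omega$. By \eqref{eq:subg} and Lemma~\ref{lem:avg}, both $\Pr[\ip{u,Y}\in G]$ and $\|w(u)-\E|X_i|\cdot A_i\|$ are at most $m^{-\Omega(1/c^2)}\le\zeta/2$. Take $t=\E|X_i|\in[q,C]$.
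\end{proof}

Conversely, a vector that passes is close to a combination of a constant number of columns.

\begin{lemma}\label{lem:junta}
Suppose $u$ passes, and let $S=S(u)=\{j:|\ip{u,A_j}|\ge1/(4C)\}$. Then $1\le|S|\le17C^2$, and $u=\sum_{j\in S}x_jA_j+e$, where $\|e\|\le q/2$, $|x_j|\ge1/(5C)$ and $\sum_jx_j^2=1+o(1)$. Moreover $\ip{u,A_l}=o(1)$ for $l\notin S$, and $Z_0=\sum_{j\in S}x_jX_j$ satisfies $\Pr[|\ip{u,Y}-Z_0|>\omega]\le\zeta$.
\end{lemma}

\begin{proof}
Any set $T$ of at most $18C^2$ columns has $\|A_T^TA_T-I\|=o(1)$, and hence $\sum_{j\in T}\ip{u,A_j}^2\le1+o(1)$. This forces $|S|\le17C^2$.

Let $Z=\ip{u,Y}$ and $j\notin S$. Form $Z'$ by resampling $X_j$ conditioned on $\Omega$. Then $Z'$ has the same distribution as $Z$, $\E[\phi(Z')X_j]=0$, and $|Z-Z'|\le1/2$. Two points outside $G$ on which $\phi$ differs are more than $1/2$ apart. So $\phi(Z)\ne\phi(Z')$ with probability at most $6\zeta$, and $|\E[\phi(Z)X_j]|\le12C\zeta$. Therefore $w(u)=\sum_j\E[\phi(Z)X_j]A_j$ is within $12Cm\zeta$ of the span of $A_S$. Since $\|w(u)-tu\|\le3\zeta$ for some $t\ge q$, the vector $u$ is within $15Cm\zeta/q\le q/2$ of this span. In particular $S\ne\emptyset$.

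The columns have pairwise inner products $o(1)$, so $\|x\|=1+o(1)$, $x_j=\ip{u,A_j}+o(1)$ for $j\in S$, and $\ip{u,A_l}=o(1)$ for $l\notin S$. Finally,
\[
Z-Z_0=\sum_{j\in S}x_j(\ip{A_j,Y}-X_j)+\ip{e,Y}.
\]
Conditioned on $\Omega$ this is a linear form whose coefficient vector has norm $O(\delta+q)$, so \eqref{eq:subg} gives the last statement.
\end{proof}

Call a passing vector \emph{genuine} if $|S|=1$, and \emph{spurious} otherwise. A genuine vector with $S=\{i\}$ is within $q$ of $\pm A_i$, and has $\pi(u)\le q_i+\zeta$. For any passing vector, with probability at least $1-4\zeta$ we have both $\ip{u,Y}\notin G$ and $|\ip{u,Y}-Z_0|\le\omega$. Since $|x_j|>2\omega$, this gives
\begin{gather}
\Pr\big[\,2\omega<|Z_0|<1-2\omega\ \text{ or }\ |Z_0|>C+2\omega\,\big]\le4\zeta,\label{eq:gap}\\
\pi(u)\ge\Pr[|\Omega\cap S|=1]-4\zeta.\label{eq:freq}
\end{gather}

\begin{lemma}\label{lem:spurious}
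Under condition {\rm(b)} or {\rm(c)} of Definition~\ref{def:sep} there are no spurious vectors. Under condition {\rm(a)}, a spurious vector has $\pi(u)\ge\max_{j\in S}q_j+q/2-4\zeta$.
\end{lemma}

\begin{proof}
Suppose $|S|\ge2$. Under (a), number the elements of $S$ as $1,2,\dots$ in order of decreasing frequency. By Bonferroni's inequality,
\[
\Pr[|\Omega\cap S|=1]\ge\sum_{j\in S}q_j-2\sum_{i<j}\Pr[i,j\in\Omega]\ge q_1+\sum_{j\ge2}q_j\Big(1-\frac{2|S|}{100C^2}\Big)\ge q_1+\frac q2,
\]
and we apply \eqref{eq:freq}.

Under (b), choose $j\in S$ with $|x_j|\le0.72$. With probability at least $q$ we have $\Omega\cap S=\{j\}$ and $|X_j|\le1.1$. Then $1/(5C)\le|Z_0|\le0.8$, which contradicts \eqref{eq:gap}.

Under (c) the values are uniform signs, $|S|\le17$ and $2\omega=0.02$. Call $T\subseteq S$ \emph{likely} if $\Pr[\Omega\cap S=T]\ge2^{-17}q$. By \eqref{eq:gap}, for a likely $T$ every signed sum $\sum_{j\in T}\pm x_j$ is within $0.02$ of $\{0,\pm1\}$. Each $j\in S$ belongs to a likely set. Changing the sign of $x_j$ in such a sum shows that $|x_j|$, which is at least $1/5$, is within $0.02$ of $1/2$ or $1$. Since $\sum_jx_j^2=1+o(1)$ and $|S|\ge2$, we must have $|S|=4$, with every $|x_j|$ within $0.02$ of $1/2$. By (c) some likely $T$ has size $1$, $3$ or $4$. But then $\sum_{j\in T}|x_j|$ is not within $0.02$ of $\{0,1\}$, a contradiction.
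\end{proof}

\begin{algorithm}
\caption{{\sc SelectColumns}, \textbf{Input:} samples and a list of unit vectors}
\begin{enumerate}\itemsep0pt\small
\item Keep the vectors that pass.
\item Mark $u$ if some passing $u'$ has $|\ip{u,u'}|\ge1/(8C)$ and $\hat\pi(u')<\hat\pi(u)-q/4$, where $\hat\pi$ is the estimate of $\pi$.
\item Output a maximal set of unmarked vectors whose pairwise inner products have magnitude at most $1/2$.
\end{enumerate}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:arb}, without noise]
By Lemma~\ref{lem:regular} all columns are visible. Theorem~\ref{thm:list} with $\epsilon=\zeta/(2C)$ gives the list. Now suppose that $X$ is separating, and run {\sc SelectColumns}. By Claim~\ref{claim:pass}, each column has a genuine vector in the list.

A spurious $u$ is marked: by Lemma~\ref{lem:spurious} we can take $u'$ to be a genuine vector for any $j\in S(u)$. A genuine $u$ with $S(u)=\{i\}$ is not marked. Indeed, if $u'$ passes and $|\ip{u,u'}|\ge1/(8C)$, then $i\in S(u')$ by Lemma~\ref{lem:junta}. By \eqref{eq:freq} and Lemma~\ref{lem:spurious}, $\pi(u')\ge q_i-4\zeta\ge\pi(u)-5\zeta$. So the unmarked vectors are exactly the genuine ones, and the last step keeps one for each column.
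\end{proof}

\subsection{Noise Tolerance}\label{sec:noise}

Suppose we observe $\tilde Y=Y+\xi$, where $\xi\sim N(0,\sigma^2I)$ and $\sigma\le c/\sqrt{\log m}$. We define $w$, $\pi$ and the test in terms of $\tilde Y$. The samples enter the proof of Theorem~\ref{thm:arb} in three places.

\emph{Moments.} Generate an independent copy $\xi'$ of the noise. All moments of $\xi+\sqrt{-1}\,\xi'$ of positive order vanish, so the real part of $(\tilde Y+\sqrt{-1}\,\xi')^{\otimes d}$ is an unbiased estimate of $\E Y^{\otimes d}$. It has variance $\poly(m)$ for constant $d$. Thus {\sc RoughColumns} and the set $\mathcal K$ are unaffected.

\emph{Averaging.} We have $\E[\sgn(X_i)\xi]=0$, and $\E[\ip{r,\tilde Y}^2\mid\Omega]\le4.5C^2$ for unit $r$. For $\|u\|\le1$, the proof of Lemma~\ref{lem:avg} has one more bad event, $|\ip{u,\xi}|\ge1/4$. It adds $6Ce^{-1/(64\sigma^2)}$ to the bound, which is below any given inverse polynomial if $c$ is small.

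\emph{Testing.} The term $\ip{u,\xi}$ exceeds $\omega/2$ in magnitude with probability $m^{-\Omega(1/c^2)}$, so the tail bounds in Claim~\ref{claim:pass} and Lemma~\ref{lem:junta} still hold. The only other change in Lemma~\ref{lem:junta} is that $w(u)$ has the extra term $\E[\phi(Z)\xi]=\E[\phi(Z)\ip{u,\xi}]\,u$, where now $Z=\ip{u,\tilde Y}$. We bound it by resampling $\xi$, just as we resampled $X_j$. The event that both copies of $\ip{u,\xi}$ have magnitude at most $1/4$ contributes at most $3\zeta$, and its complement contributes at most $\zeta$. So the bound $15Cm\zeta/q$ is still valid. This completes the proof of Theorem~\ref{thm:arb}.

\section{Refining the Solution}\label{sec:refine}

Without noise we can converge geometrically. We use a damped version of {\sc IterativeAverage} from \cite{AGM}, and analyze it under RIP.

\begin{lemma}\label{lem:refine}
Suppose $A$ is $(3k,1/10)$-RIP, all $q_i\ge q$, and $\Pr[j\in\Omega\mid i\in\Omega]\le1/2$ for $i\ne j$. Given unit vectors $B_i$ with $\|B_i-A_i\|\le\epsilon\le m^{-10}$ for all $i$, we can compute unit vectors $B_i'$ with $\|B_i'-A_i\|\le(1-\frac1{5C})\epsilon$. For failure probability $\rho$, this takes time $\poly(m)\log(2/\rho)$.
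\end{lemma}

\begin{proof}
The matrix $B$ is $(3k,1/9)$-RIP, and every sample has $\|Y-BX\|\le\tau:=Ckm^{-10}$. A theorem of Cand\`es \cite{Can} states that if $B$ is $(2k,\delta)$-RIP for a constant $\delta<\sqrt2-1$, and $X$ is $k$-sparse with $\|Y-BX\|\le\tau$, then the minimizer of $\|x\|_1$ subject to $\|Y-Bx\|\le\tau$ is within $O(\tau)$ of $X$. Thresholding it gives the support and signs of $X$.

Let $P_\Omega$ be the projection onto the span of $B_\Omega$. We can compute the residual
\[
R=(I-P_\Omega)Y=(I-P_\Omega)\sum_{j\in\Omega}X_j(A_j-B_j),
\]
which has norm at most $Ck\epsilon$. Let $\hat R_i$ be the average of $\sgn(X_i)R$ over the samples with $i\in\Omega$. Let $B_i'$ be the unit vector in the direction of $B_i+\hat R_i/C$. By Hoeffding's inequality, $\poly(m)\log(2/\rho)$ samples bring each $\hat R_i$ within $\epsilon/(8C)$ of its expectation, which is
\[
M_i(A_i-B_i),\qquad\text{where }M_i=\E\big[|X_i|(I-P_\Omega)\mid i\in\Omega\big].
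\]

The matrix $M_i$ is symmetric, has norm at most $C$, and annihilates $B_i$. For a unit vector $y$ orthogonal to $B_i$,
\[
\E[\|P_\Omega y\|^2\mid i\in\Omega]\le\frac98\sum_{j\ne i}\Pr[j\in\Omega\mid i\in\Omega]\ip{B_j,y}^2\le\frac98\cdot\frac12\cdot\frac{10}9=\frac58.
\]
Here the weights are at most $1/2$ and sum to at most $k$, so the weighted sum is at most half the sum of the $2k$ largest numbers $\ip{B_j,y}^2$. Hence the eigenvalues of $M_i$ on $B_i^\perp$ lie in $[3/8,C]$. The component of $A_i-B_i$ along $B_i$ has length at most $\epsilon^2/2$. Therefore
\[
\|B_i+\hat R_i/C-A_i\|\le\Big(1-\frac3{8C}\Big)\epsilon+\frac{\epsilon^2}2+\frac\epsilon{8C}.
\]
Normalizing turns an error bound $x<1$ into at most $x/\sqrt{1-x^2}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hypotheses of Theorem~\ref{thm:arb} and condition (a) hold. So we obtain accuracy $m^{-b}\le m^{-10}$, with or without noise. Both (RIP) and (INC) imply that $A$ is $(3k,1/10)$-RIP. In the noiseless case we apply Lemma~\ref{lem:refine} $O(\log1/\epsilon)$ times, and take a union bound over the rounds.
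\end{proof}

\section{A Peeling Algorithm}\label{sec:peel}

Under (RIP), a rare column can be hidden by interference from frequent ones. As in \cite{AV}, we learn the frequent columns first. For $\pm1$ values we can then subtract them from the samples. To keep errors from accumulating, each new column is corrected and tested on the original samples.

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
Let $b'$ be the constant in Theorem~\ref{thm:list}, and let $q'=\min(q,m^{-2b'-1})$. We run the test of Section~\ref{sec:recover} with $q'$ in place of $q$, which preserves its hypotheses. Suppose that we have unit vectors $B_j$ within $q'$ of $A_j$ for all $j$ in a proper subset $J$ of $[m]$, after changing signs if necessary. Initially $J$ is empty. Replace each sample by
\[
Y'=Y-\sum_{j\in J}\phi(\ip{B_j,Y})B_j.
\]
By \eqref{eq:subg}, $\phi(\ip{B_j,Y})=X_j$ except with probability $m^{-\Omega(1/c^2)}$. The number of samples we use is a polynomial whose exponent does not depend on $c$. So with high probability every modified sample equals
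\[
AX'+\sum_{j\in J}X_j(A_j-B_j),
\]
where $X'$ is $X$ with its coordinates in $J$ set to zero. The second term has norm at most $m^{-2b'}$.

The vector $X'$ is in class $\Gamma$. By Lemma~\ref{lem:regular} the instance $(A,X')$ is regular, and its most frequent column $i\notin J$ is visible. The proof of Theorem~\ref{thm:list} uses only the norm of the perturbation and the independence of the samples. So with $\epsilon=1/m$ it gives a list containing a vector $u$ within $1/m$ of $A_i$.

Now return to the original samples, and replace every vector $u$ in the list by a normalized estimate of $w(u)$. For the vector near $A_i$, Lemma~\ref{lem:avg} applies with $\nu\le\delta+2/m$, and bounds the bias by $m^{-\Omega(1/c^2)}$. With $c$ small and enough samples, the new vector is close enough to $A_i$ to pass, by Claim~\ref{claim:pass}. By Lemma~\ref{lem:spurious}, every vector that passes is within $q'$ of a column, up to sign. We add one whose inner products with the known $B_j$ have magnitude at most $1/2$. This enlarges $J$.

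After $m$ rounds we have approximations to all the columns. We draw $p=\poly(m)$ new samples and read off their coefficients exactly, as $X_j=\phi(\ip{B_j,Y})$. Since $\E XX^T$ is diagonal with entries at least $q$, its empirical version is invertible with high probability. So the $p$ linear equations $Y=AX$ determine $A$.
\end{proof}

\section{Discussion}

We have shown that independent values, bounded away from zero, are enough to locate the columns of an RIP dictionary in polynomial time, however the supports are correlated. The exponents are large constants that depend on $C$, $\eta$ and $b$, and the algorithm of \cite{AGM} is much faster where it applies. Their theorem is also stated for coherence $\mu/\sqrt n=m^{-o(1)}$, which (INC) does not cover.

Two gaps remain between our results and sparse recovery with a known dictionary. The first is the factor $(m/k)^\eta$ in the order of the RIP. Because of it, we do not reach sparsity $n/\polylog\, n$ when $m=n^{1+\Omega(1)}$, and the question of \cite{AV} remains open in that range. The second is the factor $\sqrt{\log m}$ in the isometry constant. With a small constant in its place, Lemma~\ref{lem:regular} and Theorem~\ref{thm:list} still give a list of any desired constant accuracy when the frequencies are comparable. This includes sparsity $k=\Omega(n)$ for random dictionaries with $m=O(n)$. We leave arbitrary accuracy in that regime as an open problem.

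\begin{thebibliography}{99}\small\itemsep0pt
\bibitem{AAN} A. Agarwal, A. Anandkumar and P. Netrapalli. A clustering approach to learn sparsely-used overcomplete dictionaries. arXiv:1309.1952, 2013.
\bibitem{ABGM} S. Arora, A. Bhaskara, R. Ge and T. Ma. More algorithms for provable dictionary learning. arXiv:1401.0579, 2014.
\bibitem{AGMM} S. Arora, R. Ge, T. Ma and A. Moitra. Simple, efficient, and neural algorithms for sparse coding. In \emph{COLT}, 2015.
\bibitem{AGM} S. Arora, R. Ge and A. Moitra. New algorithms for learning incoherent and overcomplete dictionaries. In \emph{COLT}, 2014. arXiv:1308.6273.
\bibitem{AV} P. Awasthi and A. Vijayaraghavan. Towards learning sparsely used dictionaries with arbitrary supports. In \emph{FOCS}, 2018. arXiv:1804.08603.
\bibitem{BKRTV} A. Bakshi, P. Kothari, G. Rajendran, M. Tulsiani and A. Vijayaraghavan. Efficient certificates of anti-concentration beyond Gaussians. In \emph{FOCS}, 2024. arXiv:2405.15084.
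\bibitem{BBHKSZ} B. Barak, F. Brand\~ao, A. Harrow, J. Kelner, D. Steurer and Y. Zhou. Hypercontractivity, sum-of-squares proofs, and their applications. In \emph{STOC}, 2012.
\bibitem{BKS} B. Barak, J. Kelner and D. Steurer. Dictionary learning and tensor decomposition via the sum-of-squares method. In \emph{STOC}, 2015. arXiv:1407.1543.
\bibitem{BDDW} R. Baraniuk, M. Davenport, R. DeVore and M. Wakin. A simple proof of the restricted isometry property for random matrices. \emph{Constructive Approximation}, 28, 2008.
\bibitem{Can} E. Cand\`es. The restricted isometry property and its implications for compressed sensing. \emph{Comptes Rendus Math\'ematique}, 346, 2008.
\bibitem{CT} E. Cand\`es and T. Tao. Decoding by linear programming. \emph{IEEE Trans. Inform. Theory}, 51, 2005.
\bibitem{CMNPT} A. Christie, M. Moscoso, A. Novikov, G. Papanicolaou and C. Tsogka. Iterative atom refinement: a monotonicity principle for dictionary learning. arXiv:2609.23812, 2026.
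\bibitem{DH} D. Donoho and X. Huo. Uncertainty principles and ideal atomic decomposition. \emph{IEEE Trans. Inform. Theory}, 47, 2001.
\bibitem{Fri} E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. \emph{Combinatorica}, 18, 1998.
\bibitem{GVX} N. Goyal, S. Vempala and Y. Xiao. Fourier PCA and robust tensor decomposition. In \emph{STOC}, 2014.
\bibitem{MSS} T. Ma, J. Shi and D. Steurer. Polynomial-time tensor decompositions with sum-of-squares. In \emph{FOCS}, 2016. arXiv:1610.01980.
\bibitem{NT} D. Needell and J. Tropp. CoSaMP: iterative signal recovery from incomplete and inaccurate samples. \emph{Appl. Comput. Harmon. Anal.}, 26, 2009.
\bibitem{NW} A. Novikov and S. White. Dictionary learning for the almost-linear sparsity regime. In \emph{ALT}, 2023. arXiv:2210.10855.
\bibitem{OF} B. Olshausen and D. Field. Sparse coding with an overcomplete basis set: a strategy employed by V1? \emph{Vision Research}, 37, 1997.
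\bibitem{SS} T. Schramm and D. Steurer. Fast and robust tensor decomposition with applications to dictionary learning. In \emph{COLT}, 2017.
\bibitem{SWW} D. Spielman, H. Wang and J. Wright. Exact recovery of sparsely-used dictionaries. In \emph{COLT}, 2012.
\bibitem{SQW} J. Sun, Q. Qu and J. Wright. Complete dictionary recovery over the sphere I and II. \emph{IEEE Trans. Inform. Theory}, 63, 2017.
\bibitem{Tro} J. Tropp. An introduction to matrix concentration inequalities. \emph{Foundations and Trends in Machine Learning}, 8, 2015.
\end{thebibliography}

\end{document}
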